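# Reachability is not in DynProp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that directed reachability cannot be maintained under single-arc insertions and deletions by quantifier-free update formulas, whatever the arity of the auxiliary relations and however they are initialised. This was previously known only for arity at most two. The lower bound already holds for acyclic graphs of depth linear in the arity. It extends to acyclicity, strong connectivity and bipartite perfect matching. In contrast, every existential first-order sentence can be maintained once a linear order is available. Consequently, maintaining "there is an s–t path of length at most d" takes arity Θ(d).

## 1. Introduction

In the framework of Patnaik and Immerman [10], a *dynamic program* stores a finite input structure together with auxiliary relations over the same fixed domain. A *change* inserts or deletes one input tuple $\bar u$. Each auxiliary relation $R(\bar x)$ is then redefined by a formula $\varphi(\bar x,\bar u)$, which depends on $R$ and on the kind of change and is evaluated in the old state. The program *maintains* a Boolean query if a designated nullary relation always holds the answer. The *arity* of the program is the largest arity of an auxiliary relation.

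First-order update formulas give the class DynFO. Quantifier-free update formulas give the class DynProp; constants are allowed, but function symbols are not. Throughout this paper the input relations start empty and the auxiliary relations may be **initialised arbitrarily**. Our lower bounds therefore allow built-in order, arithmetic relations and non-uniform advice.

### Previous results

Reachability is in DynFO, by a theorem of Datta, Kulkarni, Mukherjee, Schwentick and Zeume [3]. Quantifiers are not needed if arcs are only inserted, or if the graph is deterministic (Hesse [6]). Whether reachability is in DynProp has remained open; see [3, 12, 16]. To our knowledge, the best lower bounds were the following.

- Zeume and Schwentick [16] ruled out programs of **arity at most two**. For higher arity they needed to weaken the model, either to symmetry-invariant initialisation from a non-empty graph or to conjunctive negation-free formulas.
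- Schwentick, Vortmeier and Zeume [12] ruled out all arities when a single change may delete a definable *set* of arcs.
- Bounds for all arities were known for other queries, including alternating reachability [5], distances [8], an $\exists^*\forall^*$ sentence [15] and ParityExists [14].

Existential sentences were known to be maintainable with precomputation and auxiliary *functions* [5]. Zeume [15] asked whether some existential sentence lies outside DynProp.

### New results

**Theorem 1.** *Directed s–t reachability is not in DynProp. More precisely, for every $k\ge2$, every quantifier-free program of arity at most $k$ errs on some sequence of insertions followed by deletions, during which the graph is acyclic and has no path with more than $4k+5$ arcs.*

**Corollary 2.** *Acyclicity of digraphs, strong connectivity, and the existence of a perfect matching in a bipartite graph are not in DynProp.*

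The next theorem answers Zeume's question under the initialisation convention above. It also shows that the depth in Theorem 1 is optimal up to a constant factor.

**Theorem 3.** *Every sentence $\exists x_1\dots\exists x_d\,\psi$, with $d\ge1$ and $\psi$ quantifier-free, is maintained by a quantifier-free program of arity at most $2d$. Its initial relations are first-order definable from a linear order.*

*For $d\ge13$, the least arity $a(d)$ of a quantifier-free program for "there is a directed s–t path with at most $d$ arcs" satisfies*
$$\lfloor (d-1)/4\rfloor\le a(d)\le 2d-2 .$$

### Method

We phrase the proof in terms of the first-order alternating automata of Iosif and Xu [7], which extend the predicate automata of [4]. Their states are predicates with data arguments. Iosif and Xu execute such an automaton symbolically, eliminating predicates by substituting the transition rules. A dynamic program is an automaton of this kind that reads its changes from last to first.

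Consider a sequence of changes that switch on suitably indiscernible vertices of a graph. We show that, from the viewpoint of any one stored tuple, this sequence is read by a fixed *finite* automaton. We then add a logarithmic number of *mask* vertices that make all these finite automata, simultaneously, forget which other vertices were switched on.

We do this in $k+1$ layers, each of which encodes one coordinate of an address into a large table. Finally we switch the masks off. Reachability now equals the addressed table entry. The program must compute it from its relations on the masks alone, and these cannot hold enough information.

## 2. Dynamic programs as alternating automata

Write $[n]=\{1,\dots,n\}$. An *ordered graph* is a finite simple undirected graph with a linear order on its vertices. Copies of ordered graphs are always induced and order-preserving.

### Switch graphs

For an ordered graph $\Gamma$ with vertex set $V$, let $D(\Gamma)$ be the following digraph. Its vertices are $s$, $t$, and two vertices $v^-,v^+$ for each $v\in V$. It has a *host arc* $u^+\to v^-$ whenever $u<v$ are adjacent in $\Gamma$. We use four kinds of *events*.

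| Event | Change |
|---|---|
| $\mathrm{on}(v)$ | insert $v^-\to v^+$ |
| $\mathrm{off}(v)$ | delete $v^-\to v^+$ |
| $\mathrm{src}(v)$ | insert $s\to v^+$ |
| $\mathrm{snk}(v)$ | insert $v^-\to t$ |

Let $D(\Gamma,w)$ be the digraph after the event sequence $w$. It is always acyclic. A *schedule* is an event sequence that first inserts absent arcs and then deletes present arcs. Its *depth* is the largest number of arcs on a directed path at any time during the sequence.

### Automata

A *$k$-ary automaton* $\mathcal A$ consists of a finite set $Q$ of $k$-ary predicate symbols and, for each $q\in Q$ and each kind of event $o$, a rule
$$q(y_1,\dots,y_k)\xrightarrow{\;o(x)\;}\delta_{q,o}(y_1,\dots,y_k,x).$$
Here $\delta_{q,o}$ is a Boolean combination of $Q$-atoms in the variables $y_1,\dots,y_k,x$. These are rules in the style of [7] without transition quantifiers, except that we allow negation.

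Let $I$ be an interpretation of $Q$ on a set $V$. For $v\in V$, define $I\cdot o(v)$ by
$$I\cdot o(v)\models q(\bar a)\iff I\models\delta_{q,o}(\bar a,v).$$
Define $I\cdot w$ for an event sequence $w$ by iteration. Write $I|_B$ for the restriction of $I$ to $B\subseteq V$.

**Lemma 4 (locality).** *Let $\pi$ be an isomorphism from $I|_B$ to $I'|_{B'}$, and let $w$ be a sequence of events on vertices of $B$. Then $\pi$ is an isomorphism from $(I\cdot w)|_B$ to $(I'\cdot\pi(w))|_{B'}$.*

*Proof.* Let $w=o_1(v_1)\cdots o_N(v_N)$. We apply the predicate elimination of [7]. Start with $q(\bar y)$ and, for $l=N,\dots,1$, replace every atom $q'(\bar z)$ by $\delta_{q',o_l}(\bar z,x_l)$. The result is a quantifier-free formula $\Phi(\bar y,x_1,\dots,x_N)$ that depends only on $q$ and $o_1,\dots,o_N$. By induction,
$$I\cdot w\models q(\bar a)\iff I\models\Phi(\bar a,v_1,\dots,v_N).$$
For $\bar a\in B^k$, the right-hand side is preserved by $\pi$. ∎

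For dynamic programs this is the Substructure Lemma of [5, 16].

**Lemma 5 (translation).** *Let $\mathcal P$ be a quantifier-free program whose input and auxiliary relations have arity at most $k$, where $k\ge2$. Fix an integer $r$ and a finite set $C$ containing the values of all constants. Consider domains of the form $(V\times[r])\cup C$. Suppose each event $o(v)$ is implemented by a fixed finite sequence of changes on $(\{v\}\times[r])\cup C$, of the same form for every $v$.*

*Then there is a $k$-ary automaton, independent of $V$, and a map from states of $\mathcal P$ to interpretations on $V$ that commutes with events. For every $v\in V$, the restriction of the interpretation to $\{v\}$ determines the answer of $\mathcal P$.*

*Proof.* Treat equality and the input relations as auxiliary relations, with their obvious quantifier-free updates. An *address* is an element of $C$ or a pair $(i,\rho)\in[k]\times[r]$. Relative to $\bar v\in V^k$, an element of $C$ denotes itself, and $(i,\rho)$ denotes $(v_i,\rho)$.

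For each relation $R$ of arity $h$ and each $h$-tuple $\bar\tau$ of addresses, introduce a predicate $q_{R,\bar\tau}$. It holds of $\bar v$ if $R$ holds of the elements denoted by $\bar\tau$.

Instantiate the update formula of $R$ at these elements and at a change belonging to $o(v)$. Each resulting atom has at most $k$ arguments, so it involves at most $k$ of $v_1,\dots,v_k,v$. It is therefore one of our predicates applied to a $k$-tuple drawn from $v_1,\dots,v_k,v$. This gives the rule for one change, and rules for successive changes compose by substitution.

The answer is the value at $(v,\dots,v)$ of the predicate for the nullary answer relation. ∎

All our lower bounds follow from the next statement.

**Proposition 6.** *For every $k$-ary automaton there is an ordered graph $\Gamma$ with the following property. For every interpretation $I$ on $V(\Gamma)$, there are schedules $w,w'$ of depth at most $4k+5$ and a non-empty set $M\subseteq V(\Gamma)$ such that:*

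1. *$(I\cdot w)|_M=(I\cdot w')|_M$;*
2. *$D(\Gamma,w)$ has an s–t path, and $D(\Gamma,w')$ has none.*

## 3. Tools

Fix a $k$-ary automaton $\mathcal A$. Constants hidden in $O(\cdot)$ depend only on $\mathcal A$.

### 3.1 Homogeneous copies

Let $I$ be an interpretation on the vertices of an ordered graph. Call $I$ *homogeneous* on an induced subgraph $H$ if every isomorphism between induced ordered subgraphs of $H$ is also an isomorphism between the corresponding restrictions of $I$.

We use the following theorem of Nešetřil and Rödl [9] and Abramson and Harrington [1]. It is the only external result in our proofs.

> For all ordered graphs $F,H$ and every integer $r\ge1$, there is an ordered graph $\Gamma$ such that, for every $r$-colouring of the copies of $F$ in $\Gamma$, some copy of $H$ in $\Gamma$ has all its copies of $F$ of one colour.

**Lemma 7.** *For every ordered graph $H$ there is an ordered graph $\Gamma$ such that every interpretation of $Q$ on $V(\Gamma)$ is homogeneous on some copy of $H$.*

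*Proof.* Given an interpretation $I$, colour each vertex set $\{v_1<\dots<v_h\}$, for $1\le h\le k$, by
$$\{(q,f): q\in Q,\ f\colon[k]\to[h],\ I\models q(v_{f(1)},\dots,v_{f(k)})\}.$$
There are at most $r=2^{|Q|k^k}$ colours.

List the ordered graphs with between $1$ and $k$ vertices, up to isomorphism, as $F_1,\dots,F_N$. Put $\Gamma_0=H$, and obtain $\Gamma_l$ by applying the theorem to $F_l$, $\Gamma_{l-1}$ and $r$. Take $\Gamma=\Gamma_N$.

Passing successively to copies of $\Gamma_{N-1},\dots,\Gamma_0$ gives a copy of $H$ in which the colour of a set depends only on its isomorphism type. Every atom involves at most $k$ vertices, so $I$ is homogeneous on this copy. ∎

### 3.2 Symbolic execution with finitely many states

The following construction extends the argument of [5] that string languages in DynProp are regular.

Let $\Sigma=\{0,1\}^k$. Consider a tuple $\bar a\in V^k$, a linearly ordered set $Z\subseteq V$ containing no entry of $\bar a$, and a colouring $\chi\colon Z\to\Sigma$.

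A *pattern* $p$ consists of a word $\kappa_1\cdots\kappa_h\in\Sigma^h$, with $0\le h\le k$, and a map $f\colon[k]\to[k+h]$. A *realisation* of $p$ is a sequence $z_1<\dots<z_h$ in $Z$ with $\chi(z_l)=\kappa_l$ for all $l$. It determines the tuple
$$p[\bar a;\bar z]=(b_{f(1)},\dots,b_{f(k)}),\qquad\text{where }(b_1,\dots,b_{k+h})=(a_1,\dots,a_k,z_1,\dots,z_h).$$

A *table* assigns a truth value to every pair $(q,p)$ of a predicate and a pattern. The set $\Theta$ of tables is finite and depends only on $\mathcal A$.

A table $\theta$ *describes* an interpretation $J$ over $(\bar a,Z,\chi)$ if, for all $q$, all $p$ and all realisations $\bar z$ of $p$,
$$J\models q(p[\bar a;\bar z])\iff\theta(q,p)\text{ is true}.$$
Such a table also describes $J$ when $Z$ is replaced by a subset. It determines every value $q(\bar a)$, through the pattern with $h=0$ and $f$ the identity.

**Lemma 8.** *There is a map $\Theta\times\Sigma\to\Theta$, written $(\theta,\kappa)\mapsto\theta\cdot\kappa$ and depending only on $\mathcal A$, with the following property. If $\theta$ describes $J$ over $(\bar a,Z,\chi)$ and $z=\min Z$, then $\theta\cdot\chi(z)$ describes $J\cdot\mathrm{on}(z)$ over $(\bar a,Z\setminus\{z\},\chi)$.*

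*Proof.* We define $(\theta\cdot\kappa_0)(q,p)$, where $p$ has the word $\kappa_1\cdots\kappa_h$. Take distinct formal variables $y_1,\dots,y_k$ and $\zeta_0<\zeta_1<\dots<\zeta_h$, and give $\zeta_l$ the colour $\kappa_l$. Consider the formula
$$\delta_{q,\mathrm{on}}\bigl(p[\bar y;\zeta_1,\dots,\zeta_h],\ \zeta_0\bigr).$$
Each of its atoms contains at most $k$ of the variables $\zeta_l$. List them in increasing order as $\bar\zeta'$. The atom is then $q'(p'[\bar y;\bar\zeta'])$ for a pattern $p'$ whose word is the colour sequence of $\bar\zeta'$. Replace each such atom by $\theta(q',p')$, and let $(\theta\cdot\kappa_0)(q,p)$ be the resulting truth value.

Now let $\kappa_0=\chi(z)$, and let $z_1<\dots<z_h$ realise $p$ in $Z\setminus\{z\}$. Since $z=\min Z$, the substitution $\zeta_0\mapsto z$, $\zeta_l\mapsto z_l$ preserves order and colours. It therefore sends each $\bar\zeta'$ to a realisation of $p'$ in $Z$. After we also substitute $\bar a$ for $\bar y$, each atom has the value $\theta(q',p')$ in $J$. Hence $q(p[\bar a;\bar z])$ has the value $(\theta\cdot\kappa_0)(q,p)$ in $J\cdot\mathrm{on}(z)$. ∎

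Thus $\Theta$ is the state set of a deterministic finite automaton over $\Sigma$. We extend the action to words, and put $\omega=|\Theta|!$.

### 3.3 Making the finite automaton forget

The next lemma is a standard property of the minimal ideal of a finite monoid. Similar extremal words appear in Sipser's lower bound for sweeping automata [13].

**Lemma 9.** *There are an integer $L\ge1$ and words $u_\Delta\in\Delta^L$, one for each non-empty $\Delta\subseteq\Sigma$, with the following property. If $e,\sigma\in\Delta^*$ and $e$ contains $u_\Delta$ as a contiguous factor, then*
$$\theta\cdot e(\sigma e)^\omega=\theta\cdot e\qquad\text{for all }\theta\in\Theta.$$

*Proof.* Define the *rank* of a word $u$ to be $|\Theta\cdot u|$. Extending a word on either side cannot increase its rank. Choose $u_\Delta$ of minimum rank in $\Delta^*$, and pad these words, each within its own alphabet, to a common length $L\ge1$.

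Both $e$ and $e\sigma e$ have this minimum rank. Put $P=\Theta\cdot e$. Then $P\cdot\sigma e\subseteq P$ and $|P\cdot\sigma e|=|P|$, so $\sigma e$ permutes $P$. Hence $(\sigma e)^\omega$ fixes $P$ pointwise. ∎

For a set $S$ and a $k$-tuple $\bar a$, let $\chi_{\bar a}(S)\in\Sigma$ be the vector whose $l$-th entry is $1$ exactly when $a_l\in S$. For a finite set $Y$, put
$$\Delta(\bar a,Y)=\{\chi_{\bar a}(S):S\subseteq Y\}.$$
The entries of $\bar a$ may repeat and may lie outside $Y$.

**Lemma 10 (masks).** *For every finite set $Y$ with $|Y|\ge2$ there is a non-empty sequence $S_1,\dots,S_\ell$ of subsets of $Y$, with $\ell=O(\log|Y|)$, such that for every $k$-tuple $\bar a$ the word $\chi_{\bar a}(S_1)\cdots\chi_{\bar a}(S_\ell)$ contains $u_{\Delta(\bar a,Y)}$ as a factor.*

*Proof.* All entries outside $Y$ behave alike, so there are at most $(|Y|+1)^k$ tuples to consider. Choose $\ell=bL$ subsets of $Y$ independently and uniformly, and split the sequence into $b$ blocks of length $L$.

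Fix $\bar a$. At each position, each letter of $\Delta(\bar a,Y)$ has probability at least $2^{-k}$. So each block spells $u_{\Delta(\bar a,Y)}$ with probability at least $2^{-kL}$, independently of the other blocks. The probability that some tuple has no such block is at most
$$(|Y|+1)^k\exp(-b\,2^{-kL}).$$
This is less than $1$ for $b=\lfloor 2^{kL}k\ln(|Y|+1)\rfloor+1$. ∎

## 4. Proof of Proposition 6

### 4.1 The graph

Put $m=k+1$, and let $n\ge2$ be an integer to be fixed shortly. We define an ordered graph $H$ with layers
$$X_0<Z_1<X_1<Z_2<\dots<Z_m<X_m .$$
The layer $X_j=[n]^j$ consists of the words of length $j$, ordered lexicographically. In particular $X_0=\{\varepsilon\}$. Every edge of $H$ will join some $Z_j$ to $Y_j=X_{j-1}\cup X_j$.

The layer $Z_j$ is built from two kinds of blocks.

- A *mask block* has $\ell$ vertices, called *masks*. Their neighbourhoods are, in order, the sets $S_1,\dots,S_\ell$ that Lemma 10 gives for $Y_j$.
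- A *wire block* has one vertex for each pair $(x,c)\in X_{j-1}\times[n]$, in lexicographic order. This vertex is adjacent exactly to $x$ and to $xc\in X_j$. We call it a *wire with label $c$*.

The layer $Z_j$ consists of $\omega+1$ mask blocks and $\omega$ wire blocks, all disjoint, in the order
$$\text{mask},\ \text{wire},\ \text{mask},\ \dots,\ \text{wire},\ \text{mask}.$$

Let $M$ be the set of all masks in all layers. Since $|Y_j|\le2n^m$, we have $1\le|M|=O(\log n)$. Fix $n$ so large that
$$m\,|Q|\,|M|^k<n. \tag{1}$$

Let $\Gamma$ be the graph that Lemma 7 gives for $H$. It depends only on $\mathcal A$. Given an interpretation $I$ on $V(\Gamma)$, identify $H$ with a copy in $\Gamma$ on which $I$ is homogeneous.

### 4.2 The schedules

For $\mathbf i=i_1\cdots i_m\in[n]^m$ and $T\subseteq X_m=[n]^m$, define
$$w(\mathbf i,T)=\alpha_1(i_1)\cdots\alpha_m(i_m)\;\beta(T)\;\gamma,$$
where each part treats its vertices in increasing order:

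- $\alpha_j(c)$ switches on all masks of $Z_j$ and all wires of $Z_j$ with label $c$;
- $\beta(T)$ performs $\mathrm{src}(\varepsilon)$, switches on $X_1\cup\dots\cup X_{m-1}$, and performs $\mathrm{snk}(x)$ for every $x\in T$;
- $\gamma$ switches off all masks.

**Claim A.** *The schedule $w(\mathbf i,T)$ has depth at most $4k+5$. The digraph $D(\Gamma,w(\mathbf i,T))$ has an s–t path if and only if $\mathbf i\in T$.*

*Proof.* Consider a directed path at any time during the schedule. The vertices $v$ whose arc $v^-\to v^+$ it uses form an increasing path in $\Gamma$. They all lie in the $2m-1$ layers $Z_1,X_1,\dots,X_{m-1},Z_m$. These layers are independent sets, because $H$ is induced, so there are at most $2m-1$ such vertices.

Two successive host arcs on the path are separated by an arc $v^-\to v^+$, so the path has at most $2m$ host arcs. It has at most two arcs incident with $s$ or $t$. The total is at most $4m+1=4k+5$.

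At the end of the schedule, s–t paths correspond to increasing paths in $H$ from $\varepsilon$ to a vertex of $T$ whose inner vertices are switched on. All masks are off. From $x\in X_{j-1}$, the remaining wires lead to $xi_j$ and to no other vertex. So the only vertex of $X_m$ reached from $\varepsilon$ is $\mathbf i$. ∎

### 4.3 Each coordinate is invisible outside its layer

Let
$$K(\mathbf i,T)=I\cdot\alpha_1(i_1)\cdots\alpha_m(i_m)\,\beta(T)$$
be the interpretation just before the masks are switched off.

**Claim B.** *For each $j\in[m]$, the restriction of $K(\mathbf i,T)$ to $W_j=V(H)\setminus Z_j$ does not depend on $i_j$.*

*Proof.* Fix $T$ and all coordinates of $\mathbf i$ other than $i_j$. Put
$$J=I\cdot\alpha_1(i_1)\cdots\alpha_{j-1}(i_{j-1}).$$
All events that follow $\alpha_j(i_j)$ in the definition of $K(\mathbf i,T)$ are on vertices of $W_j$. By Lemma 4, it suffices to show that $(J\cdot\alpha_j(c))|_{W_j}$ does not depend on $c$.

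Fix $\bar a\in W_j^k$. Colour each $z\in Z_j$ by
$$\chi(z)=\chi_{\bar a}(N_H(z)),$$
where $N_H(z)$ is the neighbourhood of $z$ in $H$. All these colours lie in $\Delta=\Delta(\bar a,Y_j)$.

We first show that some table describes $J$ over $(\bar a,Z_j,\chi)$. Let $\bar z$ and $\bar z'$ be two realisations of the same pattern. Let $B$ consist of the entries of $\bar a$ together with $Z_1\cup\dots\cup Z_{j-1}$. Let $\pi$ fix $B$ pointwise and send $\bar z$ to $\bar z'$. Then $\pi$ is an isomorphism of induced ordered subgraphs of $H$:

- it preserves order, because $\bar z,\bar z'$ are increasing and $Z_j$ is an interval of $H$ disjoint from $B$;
- it preserves adjacency to the entries of $\bar a$, because $\bar z$ and $\bar z'$ have the same colours;
- it preserves all other adjacencies, because $Z_1\cup\dots\cup Z_m$ is an independent set.

By homogeneity, $\pi$ is an isomorphism between the corresponding restrictions of $I$. The events leading from $I$ to $J$ are on vertices of $B$, which $\pi$ fixes. By Lemma 4, $\pi$ is also an isomorphism between the corresponding restrictions of $J$.

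Thus the value of $q(p[\bar a;\bar z])$ in $J$ is the same for all realisations $\bar z$ of $p$. Let $\theta(q,p)$ be this value, and choose it arbitrarily if $p$ has no realisation. The table $\theta$ describes $J$ over $(\bar a,Z_j,\chi)$ and does not depend on $c$.

Now $\alpha_j(c)$ switches on a subset of $Z_j$ in increasing order. The colours of these vertices spell
$$e(\sigma_c e)^\omega,$$
where $e\in\Delta^*$ is the colour word of a mask block and $\sigma_c\in\Delta^*$ is the colour word of the wires with label $c$ in a wire block. By Lemma 10, $e$ contains $u_\Delta$.

Apply Lemma 8 repeatedly to this subset. It shows that the values $q(\bar a)$ in $J\cdot\alpha_j(c)$ are determined by the table $\theta\cdot e(\sigma_ce)^\omega$. By Lemma 9 this table equals $\theta\cdot e$, which does not depend on $c$. Since $\bar a\in W_j^k$ was arbitrary, the claim follows. ∎

### 4.4 Counting

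The last step is the usual counting argument for simultaneous multiparty protocols [2, 11].

Define the *signature* of a set $T\subseteq[n]^m$ as follows. For every $j\in[m]$ and every choice of the $k$ coordinates $(i_l)_{l\ne j}$, record the restriction
$$K(\mathbf i,T)|_{M\setminus Z_j}.$$
By Claim B, this is well defined without specifying $i_j$.

Each restriction takes at most $|Q||M|^k$ bits. By (1), a signature takes at most
$$m\,n^k\,|Q|\,|M|^k<n^{k+1}=n^m$$
bits. There are $2^{n^m}$ sets $T$, so two distinct sets $T,T'$ have the same signature. Exchanging them if necessary, choose $\mathbf i\in T\setminus T'$.

There are $k+1$ layers $Z_j$, so every $k$-tuple over $M$ lies in $M\setminus Z_j$ for some $j$. Equality of signatures therefore gives
$$K(\mathbf i,T)|_M=K(\mathbf i,T')|_M .$$
All events of $\gamma$ are on vertices of $M$. By Lemma 4,
$$(I\cdot w(\mathbf i,T))|_M=(I\cdot w(\mathbf i,T'))|_M .$$
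By Claim A, both schedules have depth at most $4k+5$, and only the first produces an s–t path. This proves Proposition 6. ∎

## 5. The lower bounds

**Proof of Theorem 1.** Let $\mathcal P$ be a quantifier-free program of arity at most $k$. Apply Lemma 5 with $r=2$ and $C=\{s,t\}$, and let $\Gamma$ be the graph that Proposition 6 gives for the resulting automaton.

Initialise $\mathcal P$ on the vertex set of $D(\Gamma)$ and insert the host arcs in any order. Let $I$ be the interpretation corresponding to the state reached. Proposition 6 gives two schedules of depth at most $4k+5$. By Lemma 5, $\mathcal P$ gives the same answer after both. Exactly one of them produces an s–t path, so one of the answers is wrong. ∎

**Proof of Corollary 2.** For each query we transform $D=D(\Gamma,w)$ so that the answer determines whether $D$ has an s–t path. Each event remains a single edge change of the form required by Lemma 5. The proof of Theorem 1 then applies, starting from the transform of $D(\Gamma)$.

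*Acyclicity.* Add the arc $t\to s$. Since $D$ is acyclic, the result has a cycle exactly when $D$ has an s–t path.

*Strong connectivity.* Add arcs from $t$ to all other vertices, and arcs into $s$ from all other vertices. A simple s–t path uses none of these arcs. So the result is strongly connected exactly when $D$ has an s–t path.

*Perfect matching.* Take a left vertex $x_L$ for each vertex $x\ne t$ of $D$, and a right vertex $x_R$ for each $x\ne s$. Join $x_L$ to $y_R$ for each arc $x\to y$. Also join $x_L$ to $x_R$ for each $x\notin\{s,t\}$. Here $r=4$ and $C=\{s_L,t_R\}$.

An s–t path gives a perfect matching: use its arcs, and use $x_Lx_R$ for all vertices off the path. Conversely, a perfect matching defines a bijection $V(D)\setminus\{t\}\to V(D)\setminus\{s\}$. Iterating this bijection from $s$ never repeats a vertex, so it follows arcs of $D$ until it reaches $t$. ∎

## 6. The upper bound

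**Proof of Theorem 3.** Store a linear order on the domain. A *range* is a set of one of the five shapes
$$\{a\},\qquad(a,b),\qquad(-\infty,b),\qquad(a,\infty),\qquad(-\infty,\infty).$$
Each shape has at most two parameters.

Up to propositional equivalence, there are finitely many quantifier-free formulas $\varphi(x_1,\dots,x_d)$ over the input vocabulary. For each such $\varphi$ and each choice of $d$ shapes, keep a relation on the parameters with the meaning
$$R_\varphi(U_1,\dots,U_d)\iff\text{some }\bar x\in U_1\times\dots\times U_d\text{ satisfies }\varphi .$$
It has arity at most $2d$, and its initial value is first-order definable from the order. The answer is the nullary relation $R_\psi$ in which every range is the whole domain.

Suppose a tuple $\bar u$ is inserted into or deleted from an input relation $S$. Split each interval $U_i$ into the singletons $\{u_l\}$ that it contains and the remaining open intervals, which may be empty. Leave singleton ranges as they are. The pieces are ranges whose parameters come from those of $U_i$ and from $\bar u$. Their list is determined by the order type of these parameters, which a quantifier-free formula can test.

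In terms of the old relation, a new atom $S(\bar y)$ means
$$S(\bar y)\vee\bar y=\bar u\quad\text{after an insertion},\qquad S(\bar y)\wedge\bar y\ne\bar u\quad\text{after a deletion}.$$
On a product of pieces, every equation $x_i=u_l$ has a fixed truth value, again determined by the order type. Equations between constants and the $u_l$ can be tested directly. So, on that product, $\varphi$ in the new structure is equivalent to a quantifier-free formula $\varphi'(x_1,\dots,x_d)$ in the old structure that does not mention $\bar u$.

After a quantifier-free case distinction, the new value of $R_\varphi(U_1,\dots,U_d)$ is therefore the disjunction of the old values of the appropriate relations $R_{\varphi'}$ on the boundedly many products of pieces. This is the required update formula.

Finally, the existence of an s–t path with at most $d$ arcs is expressed by
$$\exists x_1\dots\exists x_{d-1}\ \bigwedge_{i=0}^{d-1}\bigl(x_i=x_{i+1}\vee E(x_i,x_{i+1})\bigr),\qquad\text{with }x_0=s,\ x_d=t.$$
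Hence $a(d)\le2d-2$.

For $d\ge13$, put $k=\lfloor(d-5)/4\rfloor\ge2$. On graphs whose paths have at most $4k+5\le d$ arcs, this query coincides with reachability. Theorem 1 gives $a(d)\ge k+1=\lfloor(d-1)/4\rfloor$. ∎

## 7. Scope

The proof uses arc directions to make the unused part of the Ramsey graph irrelevant. It uses the absence of auxiliary functions in Lemma 4. It therefore does not decide whether undirected reachability under edge changes is in DynProp, or whether directed reachability has a quantifier-free program with auxiliary functions (the class DynQF).

## References

1. F. G. Abramson and L. A. Harrington. Models without indiscernibles. *J. Symbolic Logic* 43, 1978.
2. L. Babai, A. Gál, P. G. Kimmel and S. V. Lokam. Communication complexity of simultaneous messages. *SIAM J. Comput.* 33, 2003.
3. S. Datta, R. Kulkarni, A. Mukherjee, T. Schwentick and T. Zeume. Reachability is in DynFO. *J. ACM* 65, 2018. arXiv:1502.07467.
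4. A. Farzan, Z. Kincaid and A. Podelski. Proof spaces for unbounded parallelism. *POPL*, 2015.
5. W. Gelade, M. Marquardt and T. Schwentick. The dynamic complexity of formal languages. *ACM Trans. Comput. Logic* 13, 2012. arXiv:0812.1915.
6. W. Hesse. *Dynamic Computational Complexity.* PhD thesis, University of Massachusetts Amherst, 2003.
7. R. Iosif and X. Xu. First order alternation. arXiv preprint, November 2018.
8. P. Muñoz, N. Vortmeier and T. Zeume. Dynamic graph queries. *ICDT*, 2016. arXiv:1512.05511.
9. J. Nešetřil and V. Rödl. Partitions of finite relational and set systems. *J. Combin. Theory Ser. A* 22, 1977.
10. S. Patnaik and N. Immerman. Dyn-FO: a parallel, dynamic complexity class. *J. Comput. Syst. Sci.* 55, 1997.
11. P. Pudlák, V. Rödl and J. Sgall. Boolean circuits, tensor ranks, and communication complexity. *SIAM J. Comput.* 26, 1997.
12. T. Schwentick, N. Vortmeier and T. Zeume. Dynamic complexity under definable changes. *ICDT*, 2017. arXiv:1701.02494.
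13. M. Sipser. Lower bounds on the size of sweeping automata. *J. Comput. Syst. Sci.* 21, 1980.
14. N. Vortmeier and T. Zeume. Dynamic complexity of Parity Exists queries. *Log. Methods Comput. Sci.* 17(4), 2021. arXiv:1910.06004.
15. T. Zeume. The dynamic descriptive complexity of k-clique. *Inf. Comput.* 256, 2017. arXiv:1610.09089.
16. T. Zeume and T. Schwentick. On the quantifier-free dynamic complexity of Reachability. *Inf. Comput.* 240, 2015. arXiv:1306.3056.
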